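\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\osc{\operatorname{osc}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\diag{\operatorname{diag}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Quadratic maps with non-resonant basins]{Basins of attraction without resonances for quadratic polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the snail lemma fails for polynomial maps of several variables. For every $n\ge 40$ there is a polynomial self-map of $\C^n$ of degree two with a connected invariant domain attracted to a fixed point whose eigenvalues have modulus one and satisfy no multiplicative relation. Such maps are dense in an explicit finite-dimensional family. They are obtained from multi-resonant maps through infinitely many parabolic implosions, none of which destroys the basin.
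\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide whether a polynomial map needs a resonance in order to attract an open set to a neutral fixed point. We show that it does not.

Let $F$ be a germ of biholomorphism of $\C^n$ fixing $0$, whose eigenvalues $\lambda_1,\ldots,\lambda_n$ have modulus one. A {\sl basin of attraction} is a non-empty open set $B$ with $F(B)\subset B$ on which the iterates $F^{\circ t}$ tend to $0$. The fixed point is {\sl totally irrational} if $\lambda^k\neq1$ for all $k\in\Z^n\setminus\{0\}$. In that case there are no resonances, and $F$ is formally linearizable.

For $n=1$, a basin can exist only when the multiplier is a root of unity. For connected basins this is the snail lemma, a key step in the classification of Fatou components \cite[\S16]{Mi}. P\'erez-Marco \cite{PM1,PM2}, answering questions of Dulac and Fatou, proved that no non-trivial orbit converges to an irrationally indifferent point. Lyubich, Radu and Tanase \cite{LRT} extended his theory to germs of $\C^2$ with one neutral and one attracting eigenvalue.

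With several neutral eigenvalues, roots of unity are no longer needed. Bracci and Zaitsev \cite{BZ} found that a single relation $\lambda^P=1$, $P\in\N^n$, can create a basin. Bracci, Raissy and Zaitsev \cite{BRZ} treated {\sl multi-resonant} germs, where the resonances have several generators, by applying Hakim's theory \cite{Ha} to the dynamics of the resonant monomials. This has led to Fatou components biholomorphic to $\C\times(\C^*)^{n-1}$ \cite{BRS} and to sectorial normal forms \cite{CS}. In all these works the attraction comes from a resonant term of the normal form, and we know of no published example of a basin at a totally irrational point.

We look for such an example among polynomial maps, where only finitely many parameters can be adjusted. Write a point of $\C^{40}$ as $W=(W_j)_{j\in\Z/5}$, with {\sl blocks} $W_j=(\xi_j,\eta_j,y_{j,1},\ldots,y_{j,6})$, and put
\[
M_j=1+\xi_j+\eta_j+\sum_{l=1}^3y_{j-1,l}+\sum_{l=4}^6y_{j+1,l}.
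\]
Let $\T$ be the unit circle. For $(\lambda,\mu,\sigma)\in\T^{10}\times\T^{30}\times\C^{30}$ consider the quadratic map
\begin{equation}\label{family}
F:\quad \xi_j\mapsto\lambda_{j,1}\xi_jM_j,\quad
\eta_j\mapsto\lambda_{j,2}\eta_jM_j,\quad
y_{j,l}\mapsto\mu_{j,l}\,(y_{j,l}M_j+\sigma_{j,l}\xi_j^2).
\end{equation}
Its eigenvalues at $0$ are the $\lambda$'s and the $\mu$'s. We prove the following.

\begin{theorem}\label{main}
For a dense set of parameters in $\T^{10}\times\T^{30}\times\C^{30}$, the origin is a totally irrational fixed point of the map \eqref{family}, and there is a connected open set $B$ with $0\in\partial B$ such that $F(B)\subset B$ and $F^{\circ t}\to0$ uniformly on $B$.

Consequently, for every $n\geq40$, quadratic maps of $\C^n$ with these properties exist for a dense set of eigenvalues in $\T^n$.
\end{theorem}

In particular, a polynomial map can have a Fatou component attracted to a formally linearizable neutral fixed point on its boundary.

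The map is a limit of $5$-resonant maps in the sense of \cite{BRZ}, with one resonance in each block. At each step one resonance is broken and replaced by another of much higher order. This is a parabolic implosion, and in one variable it would send the orbits back to a definite distance from the origin. Here a weak coupling with the next block holds them near the origin. A second coupling keeps different orbits in phase, so that a whole open set survives. Approximation by resonant systems goes back to Anosov and Katok \cite{AK}. For parabolic implosion see \cite{Do}, and \cite{BSU,Bi,ABDPR} in two variables. The cyclic exchange of roles among the blocks resembles the cycles of May and Leonard \cite{ML}.

The difficulty specific to polynomial maps is that every new resonance brings new resonant coefficients. Some of them must vanish exactly, and we cannot add terms to the map to cancel them. This is what the variables $y_{j,l}$ are for. As functions of the eigenvalues $\mu_{j,l}$, the new coefficients have poles which become dense on the circle, so an arbitrarily small change of the same parameters cancels them at every step.

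The paper is organized as follows. Section \ref{preli} studies the differential equation which models one implosion. Section \ref{res} computes the normal forms of the multi-resonant members of the family and proves the cancellation result. Section \ref{dyn} contains the inductive step (Proposition \ref{step}) and the proof of Theorem \ref{main}. Section \ref{final} discusses the speed of convergence and the limits of the result.

\section{Preliminaries on a quadratic vector field in $\C^2$}\label{preli}

We use the classical theorem of Briot and Bouquet (see \cite[Ch.~4]{IKSY}) in the following form. Let $f(s,w,c)$ be holomorphic near a zero $(0,w_0,0)$, and assume that no eigenvalue of $\partial_wf$ there is a non-negative integer. Then $s\,dw/ds=f(s,w,c)$ has a solution $w(s,c)$ which is holomorphic near $(0,0)$ and satisfies $w(0,0)=w_0$.

For small $c\ge0$ put
\[
\gamma=c^2,\qquad \nu_1=\frac{1-\gamma}{1+c\gamma},\qquad \nu_2=\frac{1+c}{1+c\gamma},
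\]
so that $\nu_1+\gamma\nu_2=1=\nu_2-c\nu_1$. Consider the system
\begin{equation}\label{ode}
\dot\varphi=\varphi\,(i-\varphi-\gamma\psi),\qquad \dot\psi=\psi\,(-\psi+c\varphi),
\end{equation}
where the dot is the derivative in the real variable $s$.

\begin{lemma}\label{odelemma}
For small $c>0$, system \eqref{ode} has a unique solution with $(s\varphi,s\psi)\to(\nu_1,\nu_2)$ as $s\to0^+$. It is defined for all $s>0$, and $\varphi=O(s^{-\gamma})$ and $s\psi\to1$ as $s\to+\infty$.
\end{lemma}

\begin{proof}
For $w=(s\varphi,s\psi)$ the system reads
\[
s\dot w_1=w_1(1+is-w_1-\gamma w_2),\qquad s\dot w_2=w_2(1-w_2+cw_1).
\]
Its linearization at $s=0$, $w=(\nu_1,\nu_2)$ is close to $-I$. The Briot--Bouquet theorem gives a solution. It is unique, because the distance between two solutions near $(\nu_1,\nu_2)$ increases as $s$ decreases.

Let $k(s)=(e^{is}-1)/i$, and note that $\Im k=|k|^2/2$. For $c=0$ the solution is $(\dot k/k,1/s)$. By analytic dependence on $c$, on $(0,1]$ we have $\varphi=\dot k/k+O(c/s)$ and $\psi=1/s+O(c/s)$.

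Let $\log X$ and $\log Y$ be the primitives of $\varphi$ and $\psi$ such that, at $s=1$,
\[
\log X+\gamma\log Y=i-\log\varphi,\qquad \log Y-c\log X=-\log\psi .
\]
Then \eqref{ode} becomes
\begin{equation}\label{XY}
\dot X=e^{is}Y^{-\gamma},\qquad \dot Y=X^c.
\end{equation}
On $(0,1]$ both $\log(X/k)$ and $\log(Y/s)$ are $O(c(1+|\log s|))$. Integration by parts gives
\begin{equation}\label{parts}
X(s)=k(s)Y(s)^{-\gamma}+\gamma\int_0^sk\,Y^{-1-\gamma}X^c\,dr .
\end{equation}

Suppose that on an interval $[1,S]$ we have
\begin{equation}\label{boot}
0<\arg X<\pi,\qquad \kappa|k|^2\le|X|\le1/\kappa,
\end{equation}
where $\kappa$ is a small absolute constant and $c$ is small in terms of $\kappa$. Then $X^c=1+O(c|k|^{-1/2})$, and so $Y=s(1+O(c))$ on $[1,S]$. Hence $Y^{-1-\gamma}X^c=s^{-1-\gamma}(1+O(c|k|^{-1/2}))$ on all of $(0,S]$. Put
\[
m(s)=\gamma\int_0^s(1-\cos r)\,r^{-1-\gamma}dr .
\]
For $s\geq1$, both $m(s)$ and $\gamma\int_0^s|k|^{1/2}r^{-1-\gamma}dr$ are comparable to $\gamma+1-s^{-\gamma}$, with absolute constants. Thus \eqref{parts} gives
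\[
X=ks^{-\gamma}+\gamma\int_0^sk\,r^{-1-\gamma}dr+O(cm),
\]
and therefore, with an absolute constant $C$,
\[
\Im X\geq\tfrac12|k|^2s^{-\gamma}+\tfrac12m\geq\tfrac18|k|^2(s^{-\gamma}+m),\qquad |X|\le C(s^{-\gamma}+m).
\]
Since $s^{-\gamma}+m$ is comparable to $1$, these bounds strictly improve \eqref{boot}. They also keep $X$ away from $0$. So the solution exists, and satisfies them, for all $s\geq1$.

The integral in \eqref{parts} converges absolutely at infinity. Hence $X\to X_\infty\ne0$ and $Y/s\to X_\infty^c$. The asymptotics follow from $\varphi=\dot X/X$, $\psi=\dot Y/Y$ and \eqref{XY}.
\end{proof}

\section{Multi-resonant maps in the family}\label{res}

Fix $\omega_j\in(0,2)$ such that the five numbers $e^{2\pi i\omega_j}$ are algebraically independent over $\Q$. We consider only eigenvalues of the form
\begin{equation}\label{eig}
\Lambda_j:=(\lambda_{j,1},\lambda_{j,2})=\big(e^{2\pi i\omega_j(1-r_j)},\,e^{-2\pi i\omega_jr_j}\big),\qquad 0<r_j<1.
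\end{equation}
The parameters of block $j$ are thus $(r_j,\mu_j,\sigma_j)\in(0,1)\times\T^6\times\C^6$.

\begin{definition}
The map \eqref{family} is {\sl admissible} if $r_j=a_j/q_j$ in lowest terms, with $a_j\ge2$ and $q_j\geq200$, and the $35$ numbers $e^{2\pi i\omega_j}$, $\mu_{j,l}$ are algebraically independent over $\Q$. We then put $b_j=q_j-a_j$ and $\bar q=\max_j q_j$.
\end{definition}

For an admissible map, all multiplicative relations among the eigenvalues are generated by $\lambda_{j,1}^{a_j}\lambda_{j,2}^{b_j}=1$. So the map is $5$-resonant, with resonant monomials $v_j=\xi_j^{a_j}\eta_j^{b_j}$.

Let $\mathcal G$ be the set of formal maps with invertible diagonal linear part and the following two properties.
\begin{enumerate}
\item[(G1)] Up to constant factors, $\xi_j$ and $\eta_j$ are multiplied by one and the same series.
\item[(G2)] For every monomial in a component of block $j$, the blocks whose variables occur in it form an arc of the cycle $\Z/5$ containing $j$.
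\end{enumerate}
This set is a group containing $F$, and each step of the Poincar\'e--Dulac procedure stays in it. Hence, for admissible $F$ and any $N$, there are {\sl normal coordinates of order $N$}. They are given by a polynomial map in $\mathcal G$ tangent to the identity, and in them each coordinate $x$ of block $j$ is mapped to
\begin{equation}\label{nf}
\lambda_x\,x\exp G_x(v)+O(\|W_j\|\,\|W\|^N).
\end{equation}
Here $\lambda_x$ is the eigenvalue and $G_x$ is a polynomial without constant term. For $x=\xi_j,\eta_j$ the polynomial is the same, and the error is a common factor $\exp O(\|W\|^N)$. Only finitely many divisors are used. So the form \eqref{nf}, with the same monomials $v_j$, persists for all nearby parameters and depends analytically on them.

We now compute the linear part of $G_x$. Fix a block and drop its index. Write $\lambda$ for the first entry of $\Lambda$, and let $P=(a,b)$ and $e_1=(1,0)$. We work with series in $Z=(Z_1,Z_2)$ modulo the monomials not dividing $Z^P$, and $[\,\cdot\,]_k$ denotes the coefficient of $Z^k$. Define $H=\sum H_kZ^k$ by $H_0=1$, $H_P=0$ and
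\[
(\Lambda^k-1)H_k=[(Z_1+Z_2)H^2]_k\qquad(k\neq0,P).
\]
Put
\[
A=-q\,[(Z_1+Z_2)H^2]_P,\qquad \sum g_kZ^k=\frac{Z_1H}{1+(Z_1+Z_2)H},
\]
\begin{equation}\label{yhat}
\hat y_l=\sigma_lZ_1H\sum_{k\le P-e_1}\frac{\mu_l\,g_k}{\lambda\Lambda^k-\mu_l}\,Z^k,
\end{equation}
and define the {\sl couplings} of the block by
\[
\beta^+=-\frac{[\log(1+\hat y_1+\hat y_2+\hat y_3)]_P}{A},\qquad
\beta^-=-\frac{[\log(1+\hat y_4+\hat y_5+\hat y_6)]_P}{A}.
\]
They depend only on the parameters of that block.

\begin{lemma}\label{nonzero}
For an admissible map, $A\ne0$, $H_{ne_1}\neq0$ for $0\le n\le a$, and $g_k\neq0$ for $e_1\le k\le P-e_1$. Moreover, $\beta^+$ and $\beta^-$ are non-constant polynomials in $(\sigma_1,\sigma_2,\sigma_3)$ and in $(\sigma_4,\sigma_5,\sigma_6)$ respectively.
\end{lemma}

\begin{proof}
We have $\Lambda^k=z^{h(k)}$, where $z=e^{2\pi i\omega/q}$ is transcendental and $h(k)=bk_1-ak_2$. The numbers $A,H_k,g_k$ are rational functions of $z$ with rational coefficients. It suffices to show that the ones in the statement do not vanish at $z=0$.

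As $z\to0$, $(\Lambda^k-1)^{-1}$ tends to $-1$ if $h(k)>0$ and to $0$ if $h(k)<0$. So at $z=0$ the series $\tilde H(Z)=H(-Z)$ satisfies $\tilde H_k=[(Z_1+Z_2)\tilde H^2]_k$ if $h(k)>0$, and $\tilde H_k=0$ if $h(k)<0$. All its coefficients are non-negative. They are positive when $h(k)>0$, by induction on $k_1$ for $k_2=0$ and then on $k_2$. In particular $[(Z_1+Z_2)\tilde H^2]_P\geq\tilde H_{(a,b-1)}>0$. Finally, the coefficients of $Z_1\tilde H/(1-(Z_1+Z_2)\tilde H)$ are at least those of $Z_1/(1-Z_1-Z_2)$. This proves the first assertion.

The function $h$ is injective on $\{0\le k\le P-e_1\}$. Hence the coefficient of $\sigma_l$ in the linear part of $\beta^\pm$ is a rational function of $\mu_l$ over $\Q(z)$ with a pole at $\mu_l=1$, coming from $k=P-e_1$. By algebraic independence its value is not zero.
\end{proof}

From now on we put $u_j=A_jv_j$.

\begin{lemma}\label{linear}
For every coordinate $x$ of block $j$, the linear part of $G_x$ is
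\[
-u_j/q_j-\beta^+_{j-1}u_{j-1}-\beta^-_{j+1}u_{j+1}.
\]
\end{lemma}

\begin{proof}
The coordinate subspace of block $i$ is invariant. On it $M_i=1+\xi+\eta$, and
\[
y_l/\xi\mapsto(\mu_l/\lambda)(y_l/\xi+\sigma_l\xi/M_i).
\]
So the definitions above say that, to the order considered, $Z\mapsto(ZH,\hat y)$ parametrizes a formal invariant surface on which $F$ acts by $Z\mapsto\Lambda Z\exp(-AZ^P/q)$. In normal coordinates this surface is the $(\xi_i,\eta_i)$-plane.

Its normal bundle is the sum of the $y$-directions of block $i$ and of the other four blocks. On the summand belonging to block $j$, the differential of $F$ is a constant diagonal matrix times the scalar $M_j$. A scalar change of frame removes the non-resonant terms of $\log M_j$. Two normalized frames differ by a diagonal series in $Z^P$, which does not affect the first resonant coefficient. Hence the coefficient of $v_i$ in $G_x$ is $[\log M_j]_P$, computed on the surface. This equals $-A/q$ for $j=i$, $-A\beta_i^\pm$ for $j=i\pm1$, and $0$ otherwise.
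\end{proof}

The next result is what allows us to remain in a finite-dimensional family.

\begin{proposition}\label{tuning}
Fix a block of an admissible map, integers $0\le n_l\le a-2$ for $l=1,\ldots,6$, and $\sigma^*\in\C^6$. Put $\mu^*_l=\lambda^{-n_l}$. Then there are parameters $(\mu,\sigma)$ for this block, arbitrarily close to $(\mu^*,\sigma^*)$, for which the map is admissible and $\beta^+=\beta^-=0$.
\end{proposition}

\begin{proof}
The two couplings depend on disjoint sets of parameters, so consider $\beta^+$. Write $\mu_l=\mu_l^*e^{i\theta_l}$ with $\theta_l$ real. Exactly one term of \eqref{yhat} is singular at $\theta_l=0$, namely the one with $k=P-(n_l+1)e_1$. It is divisible by $Z_2^b$, so products of two singular terms do not contribute to the coefficient of $Z^P$. Therefore
\[
\beta^+=\rho_0(\theta,\sigma)+\sum_{l=1}^3\frac{\rho_l(\theta,\sigma)}{\theta_l},
\]
where the $\rho_l$ are analytic near $\theta=0$ and polynomial in $\sigma$. For $l\geq1$ the linear part of $\rho_l(0,\cdot)$ is a non-zero multiple of $g_kH_{n_le_1}\sigma_l$, which does not vanish by Lemma \ref{nonzero}.

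It follows that the real polynomials $\Im(\rho_l\bar\rho_{l'})(0,\cdot)$, $1\le l<l'\le3$, are not identically zero. Choose $\sigma$ near $\sigma^*$ where none of them vanishes. Then the three numbers $\rho_l:=\rho_l(0,\sigma)$ are pairwise independent over $\R$, so $\sum\rho_lt_l=0$ for some non-zero reals $t_1,t_2,t_3$. For $(x_1,x_2)$ in a small closed disc about $0\in\R^2$, set
\[
\theta=\Big(\frac{\delta}{t_1+x_1},\frac{\delta}{t_2+x_2},\frac{\delta}{t_3}\Big).
\]
As $\delta\to0$, $\delta\beta^+$ converges uniformly to $\rho_1x_1+\rho_2x_2$, which is an isomorphism $\R^2\to\C$. By degree theory, $\beta^+$ has a zero in the disc for every small $\delta>0$.

At such a value of $\mu$, $\beta^+$ is a non-constant polynomial in $\sigma$, since its linear part is dominated by the poles. By Hurwitz's theorem, any sufficiently small change of $\mu$ can be compensated by a small change of $\sigma$. Admissible values of $\mu$ are dense, and the result follows.
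\end{proof}

\section{Dynamics of prepared maps}\label{dyn}

We follow compact families of orbits along which $\Re M_j>0$. The initial points are parametrized continuously by a compact connected set $K$, on which continuous determinations of $\log\xi_j$ and $\log\eta_j$ are given. These determine continuous logarithms at all times $t$, also in normal coordinates. We write $\Delta f$ for the difference of the values of $f$ at two points of $K$ at the same time, and $\osc f=\sup|\Delta f|$. By (G1), $\Delta\log(\xi_j/\eta_j)$ depends neither on time nor on the coordinates. Put
\[
\varrho=\max_j\frac{\|W_j\|}{\min(|\xi_j|,|\eta_j|)} .
\]
A bound on $\varrho$ gives $\|W_j\|^{q_j}=O(|u_j|)$.

\begin{definition}\label{prepared}
An admissible map is {\sl prepared} if $\beta_1^-$ is real, $q_0\beta_1^-\geq5$, and the other nine couplings vanish.

A prepared map {\sl captures} $K$ if $\osc\log(\xi_j/\eta_j)\le26$ for all $j$, the orbits converge uniformly to $0$, and the following hold as $t\to\infty$, in normal coordinates of order $N_0=10\bar q$:
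\begin{enumerate}
\item[(a)] $\varrho$ is bounded, $t^4u_0\to0$, and $tu_j\to1$ for $j=1,\ldots,4$, all uniformly on $K$;
\item[(b)] $\limsup\osc(1/u_1)<10$ and $\limsup\osc(\log u_0)<1$.
\end{enumerate}
\end{definition}

\begin{remark}
These conditions do not depend on the normal coordinates. Another choice multiplies $u_j$ by $\exp(\ell_j(u)+O(t^{-2}))$ with $\ell_j$ linear. This adds to $1/u_1$ a function which tends uniformly to a constant.
\end{remark}

Thus blocks $1$ to $4$ converge parabolically, while block $0$ is pulled to the origin by block $1$. The function $1/u_1$ measures time along the orbits, with a discrepancy smaller than $10$ over $K$.

\subsection{The parabolic regime}

Let $F$ be prepared and let $c,\eps\geq0$. A {\sl $(c,\eps)$-perturbation} of $F$ is a nearby map of the family which differs from $F$ only in $r_1,\mu_1,\sigma_1,\sigma_2$ and satisfies
\[
\lambda_{1,1}^{a_1}\lambda_{1,2}^{b_1}=e^{i\eps},\qquad q_1\beta_2^-=\gamma=c^2,\qquad\beta_2^+=0,\qquad |q_2\beta_1^++c|\le\eps .
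\]
Here $a_1,b_1,q_1,A_1$ are those of $F$, and $\beta_1^\pm$ are evaluated at the value of $r_1$ belonging to $F$. Let a prime denote the value at the next time. By \eqref{nf} and Lemma \ref{linear},
\begin{equation}\label{shadow}
\begin{aligned}
\log(u_0'/u_0)&=-u_0-q_0\beta_1^-u_1+E_0,\\
\log(u_1'/u_1)&=i\eps-u_1-\gamma u_2+E_1,\\
\log(u_2'/u_2)&=-u_2+cu_1+E_2,\\
\log(u_j'/u_j)&=-u_j+E_j\qquad(j=3,4).
\end{aligned}
\end{equation}
Each $E_j$ is the sum of $u_1$ times a constant of size $O(\eps)$, a polynomial in $u$ of order at least two, and a term $O(\|W\|^{N_0})$. Moreover,
\begin{equation}\label{rho}
\log(\varrho'/\varrho)=O(\eps|u|+|u|^2+\|W\|^{N_0}).
\end{equation}

Put $\nu=(\nu_1,\nu_2,1,1)$, and define $w,d\in\C^4$ and a linear form $L$ by
\[
w_j=tu_j,\qquad d_j=t\,\Delta\log u_j,\qquad L(d)=\frac{\nu_1d_1-c\nu_2d_2}{\nu_1-c\nu_2}.
\]

\begin{lemma}\label{parabolic}
Let $F$ be prepared and $C_0>0$. There are $\delta_0,C>0$ such that the following holds for all $(c,\eps)$-perturbations close enough to $F$ with $c\le\delta_0$. Let $\delta\le\delta_0$ and $T\geq1/\delta$, and assume that at time $T$, on $K$,
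\[
\varrho\le C_0,\qquad|u_0|\le T^{-4},\qquad|w-\nu|\le\delta.
\]
Then for $T\le t\le\delta_0/\eps$ we have
\begin{equation}\label{wnu}
\varrho\le2C_0,\qquad|u_0|\le T^{1/2}t^{-9/2},\qquad|w-\nu|\le C(\delta\sqrt{T/t}+\eps t).
\end{equation}
Furthermore $|d(t)|\le C(1+|d(T)|)$, and between the times $T$ and $t$ the quantities $L(d)$ and $\Delta\log u_0$ change by at most $C(\delta+\eps t)(1+|d(T)|)$.
\end{lemma}

\begin{proof}
We argue by induction on $t$. While \eqref{wnu} holds, $\|W\|^{N_0}=O(t^{-10})$, so $E_j$ and the right-hand side of \eqref{rho} are $O(t^{-2})$. This gives the bound on $\varrho$. The bound on $u_0$ follows because $\Re(q_0\beta_1^-w_1)>4.9$.

Let $-D$ be the matrix of the displayed linear terms in the last four equations of \eqref{shadow}. It satisfies $D\nu=(1,1,1,1)$, and $D\diag(\nu)$ is close to $I$. For $x=(\log(w_j/\nu_j))_j$ we obtain
\[
|x'|\le\Big(1-\frac3{4t}\Big)|x|+O(t^{-2}+\eps),
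\]
which gives the last bound in \eqref{wnu}.

Next, $t^2\Delta u_j=\tilde w_jd_j$, where $\tilde w_j$ is the logarithmic mean of the two values of $w_j$. Taking differences in \eqref{shadow} gives
\begin{equation}\label{var}
d'=d+\frac1t\big(I-D\diag(\tilde w)\big)d+O\big(t^{-2}(1+|d|)\big).
\end{equation}
The matrix $B_0=I-D\diag(\nu)$ acts by $B_0d=(d_1-d_2)(\gamma\nu_2,c\nu_1,0,0)$. So $I+B_0/t$ preserves $L(d)$, $d_3$ and $d_4$, and multiplies $d_1-d_2$ by a number in $(0,1]$. These four forms define a norm, equivalent to the usual one uniformly in $c$. By \eqref{wnu}, the sum of $|\tilde w-\nu|/t+t^{-2}$ up to time $t$ is $O(\delta+\eps t)$. Gronwall's inequality now gives the assertions on $d$ and $L(d)$. Finally, the increments of $\Delta\log u_0$ are $O(t^{-2}(1+|d|))$.
\end{proof}

\subsection{Replacing one resonance}

The family \eqref{family} is invariant under cyclic renumbering of the blocks, so the following step can be iterated.

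\begin{proposition}\label{step}
Let $F$ be prepared and capture $K$, and let $\delta_*>0$. There is an admissible map $\tilde F$ such that:
\begin{enumerate}
\item the parameters of $\tilde F$ are within $\delta_*$ of those of $F$;
\item $\|\tilde F^{\circ t}-F^{\circ t}\|<\delta_*$ on $K$ for all $t\geq0$;
\item $q_1$ is replaced by an integer larger than $1/\delta_*$, and the other $q_j$ are unchanged;
\item after block $j$ is renamed $j-1$ for every $j$, the map $\tilde F$ is prepared and captures $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\delta_*$ so small that (2) preserves the condition $\Re M_j>0$. Write $a,q,\beta$ for the values of $a_1,q_1,\beta_1^-$ at $F$. We shall choose numbers $T,c,N,R,\vartheta,\eps$, in this order.

\smallskip
\noindent{\it Step 1: coupling blocks $1$ and $2$.}
Lemma \ref{parabolic} with $c=\eps=0$ shows that $d$ is bounded for $F$, uniformly on $K\times K$. Since $\Delta(1/u_1)=-d_1+o(1)$, there is $\kappa>0$ such that, for large $t$, $|d_1|<10-3\kappa$ and $\osc\log u_0<1-3\kappa$.

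Choose $\delta$ small, and then $T$ so large that the hypotheses of Lemma \ref{parabolic} hold strictly at time $T$. They persist for all maps close to $F$. By Lemma \ref{nonzero} and the open mapping theorem, small changes of $\sigma_1,\sigma_2$ give $(c,0)$-perturbations $F_c$ with $\beta_1^-=\beta$, which tend to $F$ as $c\to0$. Fix a small $c>0$ for which Lemma \ref{odelemma} holds.

Since $L(d)=d_1+O(c|d|)$, these choices can be made so that every $(c,\eps)$-perturbation close to $F_c$ satisfies
\begin{equation}\label{early}
|d|\le C,\qquad|L(d)|\le10-\kappa,\qquad\osc\log u_0\le1-\kappa\qquad(T\le t\le\delta/\eps).
\end{equation}
They also ensure (2) for $t\le\delta/\eps$. Indeed, the orbits are close up to time $T$, and afterwards both have size $O(T^{-1/\bar q})$.

\smallskip
\noindent{\it Step 2: the new resonance.}
Let $(\tilde a,\tilde q)$ tend to infinity among the positive integer solutions of $a\tilde q-\tilde aq=1$. Replace $r_1$ by $\tilde a/\tilde q$. By \eqref{eig}, this corresponds to
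\[
\eps=2\pi\omega_1/\tilde q .
\]
The new value $\tilde\lambda$ of $\lambda_{1,1}$ tends to the old one, which is not a root of unity. So there are integers $0\le n_l\le\tilde a-2$ such that $\mu^*_l=\tilde\lambda^{-n_l}\to\mu_{1,l}$ as $\eps\to0$.

Fix $\vartheta\in\R$. By Hurwitz's theorem there are $\sigma^*$, tending to the parameter $\sigma_1$ of $F_c$, such that the couplings of the {\it old} resonance at $(\mu^*,\sigma^*)$ satisfy
\begin{equation}\label{phase}
q_2\beta_1^+=-c,\qquad q_0\beta_1^-=q_0\beta+\frac{i\vartheta}{\log(1/\eps)}.
\end{equation}
Now apply Proposition \ref{tuning} to the {\it new} resonance, moving $(\mu^*,\sigma^*)$ so little that \eqref{phase} still holds up to an error $\eps$. We obtain admissible maps $F_\eps\to F_c$. They are $(c,\eps)$-perturbations of $F$, and both couplings of their new resonance vanish. Their only non-zero coupling is $\beta_2^-=\gamma/q$, and $\tilde q\gamma/q\ge5$ for small $\eps$. So they are prepared after renaming, and they satisfy (1) and (3).

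\smallskip
\noindent{\it Step 3: times of order $1/\eps$.}
Put $s=\eps t$ and $V=u/\eps$. The last four equations of \eqref{shadow} form a consistent one-step scheme, with step $\eps$, for \eqref{ode} together with $\dot V_j=-V_j^2$, $j=3,4$. By \eqref{wnu}, every limit as $\eps\to0$ satisfies $sV_j=\nu_j+O(s)$ near $s=0$. Lemma \ref{odelemma} therefore gives
\begin{equation}\label{limit}
V\longrightarrow(0,\varphi(s),\psi(s),1/s,1/s),
\end{equation}
uniformly on $K$ and locally uniformly for $s>0$. On compact intervals of $s$, the quantities $\varrho$ and $\Delta\log u_0$ change by $o(1)$, and \eqref{var} remains valid.

Take any sequence $\eps\to0$ and any sequence of pairs of points of $K$. By \eqref{var} and \eqref{early}, along a subsequence $d$ converges to a function of $s$ which is bounded near $0$. Its components $d_3,d_4$ are constant. The pair $(d_1,d_2)/s$ solves the variational equation of \eqref{ode} along $(\varphi,\psi)$, written in logarithmic coordinates.

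The equation for $(d_1,d_2)$ has a Wronskian comparable to $s^{\gamma\nu_2-c\nu_1}$, which is unbounded as $s\to0$. So its solutions bounded near $0$ form at most a line. Translation in time provides such a solution. Hence
\begin{equation}\label{translation}
\frac1\eps\big(\Delta\log V_1,\Delta\log V_2\big)\longrightarrow-d_*\Big(\frac{\dot\varphi}{\varphi},\frac{\dot\psi}{\psi}\Big)
\end{equation}
for a constant $d_*$. As $s\to0$ we have $(d_1,d_2)\to(d_*,d_*)$, so \eqref{early} gives $|d_*|\le10-\kappa$.

Fix $R>0$ and let $t_R=\lceil R/\eps\rceil$. The sum of $u_1-\nu_1/t$ over $T\le t<t_R$ converges as $\eps\to0$, uniformly on $K$, to a limit independent of $\vartheta$. Indeed, by \eqref{wnu} a range $T'\le t\le s'/\eps$ contributes $O(\sqrt{T/T'}+s')$. The two remaining ranges converge because $F_\eps\to F_c$ and by \eqref{limit}. The sum of $E_0-u_0$ converges in the same way. Summing the first equation of \eqref{shadow} and using \eqref{phase}, we get
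\[
\log u_0(t_R)=q_0\beta\nu_1\log\eps-i\vartheta\nu_1+\ell+o(1),
\]
where $\ell$ is a continuous function on $K$, independent of $\vartheta$, with $\osc\ell\le1-\kappa$. Also $q_0\beta\nu_1>4$. Hence, for every $R$, we can choose $\vartheta$ so that for small $\eps$
\begin{equation}\label{V0}
|\arg V_0(t_R)|<1,\qquad|V_0(t_R)|\le\eps^3\qquad\text{on }K.
\end{equation}

\smallskip
\noindent{\it Step 4: a second normal form.}
Fix $N\geq20\bar q/\gamma$. Continue the normalization \eqref{nf}, for the old resonances, up to order $N$. Then divide block $j$ by $\eps^{1/q_j}$. In the rescaled variables the additional normalization is $O(\eps^{10})$-close to the identity, so the conclusions of Step 3 are unaffected. The map takes the form
\[
x\mapsto\lambda_x\,x\exp\big(\eps\,\Gamma_x(V)\big)+O(\eps^{10}\|W_j\|\|W\|^N),
\]
where the polynomials $\Gamma_x$ converge to linear forms as $\eps\to0$.

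We now remove from the $\Gamma_x$, in order of degree, all monomials $V^k$ with $k_1\geq1$ and $|k|<N$. A change $x\mapsto x\exp(gV^k)$ adds $g(e^{ik_1\eps}-1)\eps^{-1}V^k$ to $\Gamma_x$, together with terms of higher order which converge as $\eps\to0$. Since $(e^{ik_1\eps}-1)/\eps\to ik_1\ne0$, the required coefficients $g$ converge. The resulting changes of coordinates belong to $\mathcal G$, are tangent to the identity, and converge on a fixed ball. In the limit, the new $V_1,V_2$ are functions of the old $V_1,V_2$ alone, because \eqref{ode} involves no other variable.

Keeping the same letters for the new coordinates, we have
\begin{equation}\label{tail}
\begin{aligned}
\log(V_1'/V_1)&=\eps\,(i-\gamma V_2+\mathcal E_1),\\
\log(V_j'/V_j)&=\eps\,(-V_j+\mathcal E_j)\qquad(j\neq1),
\end{aligned}
\end{equation}
where
\[
\mathcal E_j=Q_j(V_0,V_2,V_3,V_4)+S_j(V)+O(\eps^9\|W\|^N).
\]
Here $Q_j$ is a polynomial of order at least two, $S_j$ is holomorphic of order at least $N$, and all bounds are uniform in $\eps$. The linear terms in \eqref{tail} are exact, because by Lemma \ref{linear} they do not depend on the parameters of block $1$. For the same reason,
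\begin{equation}\label{rho2}
\log(\varrho'/\varrho)=\eps\,O\Big(\max_{j\ne1}|V_j|^2+|V|^N+\|W\|^N\Big).
\end{equation}
Finally, an arc of $\Z/5$ which contains $0$ and $2$ but not $1$ contains $3$ and $4$. So (G2) gives
\begin{equation}\label{local}
\text{every monomial of $Q_2$ divisible by $V_0$ is divisible by $V_0V_3V_4$.}
\end{equation}
This is the reason for using five blocks.

\smallskip
\noindent{\it Step 5: all later times.}
In this step constants do not depend on $R$ or $\eps$. We take $R$ large, and then $\eps$ small in terms of $R$. Put $\tau_j=1/V_j$ and
\[
f_1=\eps^{-1}\Delta\log V_1,\qquad f_j=\eps^{-1}\Delta\tau_j\quad(j=2,3,4),\qquad f=\max_j|f_j| .
\]
By Step 3 and Lemma \ref{odelemma}, at time $t_R$ we have $\varrho\le C$ and $|V_1|\le CR^{-\gamma}$. Also $\tau_j/R$ is as close to $1$ as we wish for $j=2,3,4$, and \eqref{V0} gives $|\arg\tau_0|<1.2$ and $|\tau_0|\geq\eps^{-2}$.

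In the new coordinates, the limit solution satisfies the differential equation obtained from \eqref{tail} as $\eps\to0$. Along it, the derivatives of $\log V_1$ and of $\tau_2$ at $s=R$ are $i+O(1/R)$ and $1+O(1/R)$. So \eqref{translation} gives, at time $t_R$,
\begin{equation}\label{start}
|f_1|,\ |f_2|\le10-\kappa/2,\qquad f\le C.
\end{equation}

We claim that for all $t\geq t_R$
\begin{equation}\label{bounds}
\begin{gathered}
\varrho\le C,\qquad|V_1|\le Cs^{-\gamma/2},\qquad|V_0|\le C\min(\eps^2,1/s),\\
|\tau_j/s-1|\le1/10\qquad(j=2,3,4).
\end{gathered}
\end{equation}
While these bounds hold, $\|W\|^N$ and $|V|^{N-1}$ are $O(s^{-10})$ by the choice of $N$. Thus $\mathcal E_j=O(s^{-2})$. For $j\neq1$ this gives $\tau_j'=(\tau_j+\eps)(1+O(\eps s^{-2}))$, and so
\begin{equation}\label{tau}
\tau_j(t)=\tau_j(t_R)\big(1+O(1/R)\big)+\eps(t-t_R)\big(1+O(1/R)\big).
\end{equation}
This yields the bounds on $V_0,\tau_2,\tau_3,\tau_4$. Since $\Re V_2\geq1/(2s)$, the first equation of \eqref{tail} yields the bound on $V_1$. By \eqref{rho2}, $\log\varrho$ changes by $O(1/R)$. For large $R$ the induction closes, and the claim is proved. Applying \eqref{tau} from later and later initial times, we also get $\tau_j/s\to1$ uniformly on $K$, for every $j\neq1$.

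It remains to estimate the differences. For $j\neq1$ write $\tau_j'=\tau_j+\eps+\eps\tau_j\tilde{\mathcal E}_j$. The function $\tilde{\mathcal E}_j$ has the same form as $\mathcal E_j$, including property \eqref{local} when $j=2$. By \eqref{bounds},
\[
|\Delta V_0|\le C\eps s^{-1/2},\qquad|\Delta V_1|\le C\eps f,\qquad|\Delta V_j|\le C\eps fs^{-2}\quad(j=2,3,4).
\]
Hence $\Delta\mathcal E_1$ and all the $\Delta\tilde{\mathcal E}_j$ are $\eps\,O(fs^{-3}+s^{-3/2})$. By \eqref{local} we have the better bound $\Delta\tilde{\mathcal E}_2=\eps\,O(fs^{-3}+s^{-5/2})$. It follows that
\[
\begin{aligned}
|f_j'-f_j|&\le C\eps\,(fs^{-2}+s^{-1/2})&&(j=3,4),\\
|f_j'-f_j|&\le C\eps\,(fs^{-2}+s^{-3/2})&&(j=1,2).
\end{aligned}
\]
Gronwall's inequality gives $f\le C\sqrt s$. The second line then shows that $f_1$ and $f_2$ change by $O(R^{-1/2})$ in total. By \eqref{start}, for large $R$,
\begin{equation}\label{finalosc}
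|f_1|,\ |f_2|\le10-\kappa/4\qquad(t\geq t_R).
\end{equation}

\smallskip
\noindent{\it Step 6: conclusion.}
Fix $R$, $\vartheta$ and a small $\eps$, and let $\tilde F=F_\eps$. For $t\geq\delta/\eps$ its orbits have size $O(\eps^{1/\bar q})$ in the original coordinates. This completes the proof of (2). By \eqref{bounds} they converge uniformly to $0$.

With the rescaling undone, the coordinates of Step 4 are normal of order $N$ for the resonances of $\tilde F$. Passing to any higher order changes $\log\xi_j$ and $\log\eta_j$ by $O(\|W\|^N)=O(t^{-10})$ and keeps $\varrho$ bounded. So Definition \ref{prepared} can be checked in the present coordinates.

We have shown that $tu_j\to1$ for $j=2,3,4,0$. By \eqref{finalosc}, $\osc(1/u_2)\le10-\kappa/4$. The new resonant monomial $\tilde v=\xi_1^{\tilde a}\eta_1^{\tilde q-\tilde a}$ is $O(t^{-\gamma\tilde q/(2q)})$, hence $o(t^{-4})$. Since $a\tilde q-\tilde aq=1$,
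\[
\Delta\log\tilde v=\frac{\tilde q}{q}\,\Delta\log V_1-\frac1q\,\Delta\log\frac{\xi_1}{\eta_1}.
\]
Using \eqref{finalosc} and $\eps\tilde q=2\pi\omega_1<13$, we obtain $\osc\log\tilde v\le(130+26)/q<1$. After renaming the blocks, these are exactly conditions (a) and (b).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix a non-empty open set of parameters. It contains a point of the form \eqref{eig} for which the $e^{2\pi i\omega_j}$ are algebraically independent and no $\lambda_{j,1}$ is a root of unity. Each $\mu_{j,l}$ is then approximated by negative powers of $\lambda_{j,1}$. Replace $r_j$ by a nearby rational number with large denominator, and apply Proposition \ref{tuning}. This makes the couplings of block $j$ vanish.

Do this first for $j=1,\ldots,4$. Next make $\beta_1^-$ slightly positive, using Lemma \ref{nonzero}. Finally treat block $0$, with $q_0\geq5/\beta_1^-$. We obtain a prepared map $F_0$ in the given open set.

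For large $T$, let $K$ be the set defined in normal coordinates by
\begin{gather*}
|\log u_0+5\log T|\le\tfrac14,\qquad|1/u_j-T|\le2\quad(j\neq0),\\
|\log(\xi_j/\eta_j)|\le13,\qquad|y_{j,l}/\xi_j|\le1.
\end{gather*}
We parametrize it by the variables $\log u_j$ (with imaginary part near $0$), $\log(\xi_j/\eta_j)$ and $y_{j,l}/\xi_j$. These determine $\log\xi_j$ and $\log\eta_j$ once $\log A_j$ is fixed. Label the initial time by $T$ and apply Lemma \ref{parabolic} with $c=\eps=0$ and $\delta=3/T$. It shows that $F_0$ captures $K$.

Let $U\subset\C^{40}$ be the connected open set given by the strict inequalities. Let $p\in U$ be its center, where all the left-hand sides above vanish. One application of $F_0$ adds $1+o(1)$ to $1/u_j$ for $j\neq0$, adds $o(1)$ to $\log u_0$, and adds $2\pi i\omega_j$ to $\log(\xi_j/\eta_j)$. It leaves $y_{j,l}/\xi_j=o(1)$. Hence $F_0(p)\in U$ for large $T$. We may also assume that the orbits of $K$ stay in a compact subset of a ball on which $F_0$ and all nearby maps are injective.

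Apply Proposition \ref{step} repeatedly, with a summable sequence of small tolerances. We get maps $F_m$ converging to a map $F$ in the given open set, with $F(p)\in U$. By (2), $F_m^{\circ t}\to F^{\circ t}$ on $K$ uniformly in $t$. Therefore $F^{\circ t}\to0$ uniformly on $K$.

Each block is treated once in every five steps, so all the $q_j$ tend to infinity. Hence every non-trivial multiplicative relation among the eigenvalues fails for $F_m$ when $m$ is large. Enumerate these relations. At step $m$, make all later tolerances so small that those among the first $m$ relations which fail for $F_m$ also fail in the limit. Then the origin is totally irrational for $F$.

The set $B=\bigcup_{t\geq0}F^{\circ t}(U)$ is open and invariant, and the iterates tend to $0$ uniformly on it. It is connected because $F(U)\cap U\neq\emptyset$. Since $dF_0$ is unitary, Cauchy's estimates show that $0\notin B$. So $0\in\partial B$.

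For $n>40$, add variables $x\mapsto\lambda_x\,xM_0$, with $\lambda_x\in\T$ chosen so that the fixed point remains totally irrational. Such choices are dense. Each $|x/\xi_0|$ is constant along orbits. Hence the set $\{W\in B,\ |x|<|\xi_0|\text{ for all added }x\}$ has the required properties. \qed

\section{Final remarks}\label{final}

\subsection{Speed of convergence}

In the basins of \cite{BZ,BRZ}, orbits converge like a negative power of $t$. In Theorem \ref{main} they converge more slowly than every such power. Indeed, linearizing up to order $N$ gives $\|F(W)\|\geq\|W\|-C\|W\|^{N+1}$. So $\|F^{\circ t}(W)\|\geq c\,t^{-1/N}$ for $W\in B$ and $t\ge1$, with $c>0$ depending on $W$ and $N$.

The formal linearization of $F$ diverges, since a unitary map has no basin. In particular the eigenvalues do not satisfy Brjuno's condition \cite{Brj}.

\subsection{Limits of the result}

The dimension $40$ comes from the method, and we do not expect it to be optimal. Five blocks are needed for \eqref{local}, and each of the ten couplings uses three auxiliary variables. The proof says nothing about polynomial maps of $\C^2$.

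The maps \eqref{family} have indeterminacy points at infinity. We therefore do not obtain holomorphic endomorphisms of projective space, and it would be interesting to know whether the phenomenon occurs for them.

\end{document}
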